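\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\CC{{\mathcal C}}
\def\LL{{\mathcal L}}
\def\NN{{\mathcal N}}
\def\db{{\bar\partial}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Quasiconformal biholomorphisms]
{Quasiconformal biholomorphisms in almost complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a biholomorphism between almost complex manifolds with smooth
boundary extends to a smooth diffeomorphism of the closures if and only if
it is quasiconformal, provided that one of the boundaries carries no Levi
current. No pseudoconvexity or type condition is needed. The result applies to
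all smoothly bounded domains of a manifold with a strictly plurisubharmonic
function, and it fails if Levi currents are allowed.
\end{abstract}

\maketitle

\section*{Introduction}

C.~Fefferman \cite{fe} proved that biholomorphisms between smooth strictly
pseudoconvex domains in $\C^n$ are smooth up to the boundary. Whether the same
holds for arbitrary smoothly bounded domains is a classical question, see
\cite{pss}. The method of S.~Bell and E.~Ligocka \cite{bl,be} covers many weakly
pseudoconvex domains, but the regularity of the Bergman projection on which it
rests can fail \cite{ba84,ch}. S.~Krantz \cite{kr} studied the pseudoconvex case
under an additional hypothesis, and A.~Edigarian \cite{ed} recently treated real
analytic boundaries. For smooth boundaries, the local theorems which improve a
given finite regularity of the map require some nondegeneracy or finite type
\cite{nwy,la,bv}. Such a requirement cannot be dropped in a local statement, as
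a real hyperplane shows.

A generic almost complex manifold has no nonconstant holomorphic functions, so
that Bergman's kernel is not available. Motivated by a question of
Y.~Eliashberg, B.~Coupet, H.~Gaussier and A.~Sukhov \cite{cgs1} used stationary
discs to treat $\CC^1$ biholomorphisms between the closures of strictly
pseudoconvex almost complex domains. The $\CC^1$ assumption was removed in
\cite{cgs2,gs}, and L.~Blanc-Centi \cite{bc} considered proper maps. All these
proofs of smoothness depend on strict pseudoconvexity. For degenerate boundaries
there are results of a weaker kind, such as those of K.~Diederich and A.~Sukhov
\cite{ds} and of F.~Bertrand \cite{ber}.

In this paper we remove all convexity and nondegeneracy assumptions from the
regularity theorem of \cite{cgs1}. We also replace its $\CC^1$ hypothesis by a
bound on the distortion in the interior. Our main result (Theorem~\ref{main}) is
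the following: {\it let $F$ be a biholomorphism between the interiors of two
compact almost complex manifolds with smooth boundary, and suppose that one of
the boundaries carries no Levi current. Then $F$ extends to a $\CC^\infty$
diffeomorphism of the closures if and only if $|dF|\,|dF^{-1}|$ is bounded.}
A Levi current is a positive pluriharmonic current in the boundary, directed by
the null space of the Levi form. There is none if a strictly plurisubharmonic
function exists near the Levi degenerate points. Thus the boundaries may have
Levi form of variable rank and signature, may contain pseudoholomorphic curves,
and may have open Levi flat pieces. We know of no earlier published result of
this generality, even for integrable structures and $\CC^1$ maps. Since we
keep a hypothesis on the map, the theorem does not contain that of \cite{gs},
and it does not settle the classical question.

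The proof is global. We pull back by $F$ smooth vector fields tangent to the
boundary of the target. They satisfy a linear Cauchy--Riemann system
(Section~2). Their complex normal components solve a scalar Riemann--Hilbert
problem and gain one derivative (Section~4). Hence their derivatives of high
order are nearly holomorphic and nearly complex tangent. A plurisubharmonic
weight forces such fields to be small (Section~5). This is a quantitative form of
H.~Cartan's principle that a bounded domain admits no nontrivial holomorphic
flow with complex time. The use of a large weight comes from J.J.~Kohn \cite{ko},
and the integration by parts is of Morrey--Kohn--H\"ormander type. The new point
is that the system of Section~2 controls the Levi term of this identity,
whatever its sign. For other uses of linear equations for vector fields in
regularity problems see \cite{bs,fl}.

\section{Preliminaries}

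Throughout the paper $(\bar D,J)$ and $(\bar D',J')$ are compact connected almost
complex manifolds of real dimension $2n$, with interiors $D,D'$ and nonempty
boundaries $\Gamma,\Gamma'$. The structures are of class $\CC^\infty$ up to the
boundary. We fix smooth Hermitian metrics. A {\sl biholomorphism} is a smooth
diffeomorphism $F:D\to D'$ with $dF\circ J=J'\circ dF$. It is
{\sl quasiconformal} if $|dF_z|\,|(dF_z)^{-1}|$ is bounded on $D$, and
{\sl bi-Lipschitz} if both factors are bounded. These notions do not depend on
the metrics. We write $L_X$ for the Lie derivative and $\iota_X$ for the
contraction.

For a function $\varphi$, $\partial\varphi$ and $\db\varphi$ are the $(1,0)$ and
$(0,1)$ parts of $d\varphi$. The Levi form of a real function $\varphi$ is the
Hermitian form on $(1,0)$ vectors given by
\begin{equation}\label{levi}
\LL\varphi(Z)=-d\partial\varphi(Z,\bar Z)
=\bar Z(Z\varphi)-[\bar Z,Z]^{1,0}\varphi .
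\end{equation}
It is invariant under holomorphic maps, and
$\LL(g\circ\varphi)=g'\LL\varphi+g''|Z\varphi|^2$. The function $\varphi$ is
strictly plurisubharmonic if $\LL\varphi$ is positive definite.

We identify a neighborhood of $\Gamma$ with $\Omega=[0,1]\times\Gamma$ and denote
by $x$ the first coordinate. We do this so that $\partial_x$ is normal to
$\Gamma$. Then $T=J\partial_x$ is tangent to $\Gamma$, and we extend $T$ to
$\Omega$ independently of $x$. Thus
\begin{equation}\label{collar}
Tx=0,\qquad [T,\partial_x]=0,\qquad T-J\partial_x=O(x),\qquad
\partial x(T)|_\Gamma=i/2 .
\end{equation}
We take the collar so thin that $\partial x(T)$ does not vanish. On $\Omega$ we
use a product metric, its connection $\nabla$ and its volume $dv$. The same
objects for $D'$ are denoted by $x'$ and $T'$.

Let $H=\ker\partial x\subset T^{1,0}\Omega$, and let $e_1,\dots,e_r$ be smooth
sections which span $H$ at every point. The {\sl Levi null space} at
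$p\in\Gamma$ is
$$
\NN_p=\{Z\in H_p:\ d\partial x(Z,\bar e_j)=0\ \hbox{ for all } j\}.
$$
It depends only on $J$ and $\Gamma$. Let $S\NN$ be the compact set of unit
vectors in $\bigcup_p\NN_p$.

\begin{definition}
A {\sl Levi current} on $\Gamma$ is a probability measure $\nu$ on $S\NN$ such
that $\int\LL\varphi\,d\nu=0$ for every smooth real function $\varphi$ on
$\bar D$.
\end{definition}

The terminology follows N.~Sibony \cite{si}. The duality in the next lemma goes
back to D.~Sullivan \cite{su}.

\begin{lemma}\label{weight}
If $\Gamma$ carries no Levi current, there exist a smooth real function $\psi$
on $\Omega$, independent of $x$, and constants $A,\kappa>0$ such that on
$T^{1,0}\Omega$
\begin{equation}\label{pos}
\kappa|Z|^2\le\LL\psi(Z)
+A\Big(|Zx|^2+\sum_j|d\partial x(Z,\bar e_j)|^2+x|Z|^2\Big).
\end{equation}
\end{lemma}

\proof The restrictions of the forms $\LL\varphi$ to $S\NN$ form a linear
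subspace of $\CC(S\NN)$. If it missed the open cone of positive functions, the
Hahn--Banach theorem would give a Levi current. So some $\LL\psi$ is positive
on $S\NN$; if $S\NN$ is empty, take $\psi=0$. Since $\LL(xf)=f\LL x=0$ on $S\NN$
for every smooth $f$, we may replace $\psi(x,p)$ by $\psi(0,p)$. On unit vectors
the expression in parentheses vanishes exactly on $S\NN$. Now (\ref{pos})
follows by compactness. \qed

\smallskip
We recall the interior estimates for holomorphic maps.

\begin{lemma}\label{interior}
Let $f_k$ be a locally uniformly bounded sequence of maps from an open subset of
$\R^{2n}$ to a closed half-space of $\R^{2n}$. Suppose that they are holomorphic
for structures which converge smoothly on compact sets. If the $df_k$ are
locally uniformly bounded, so are all higher derivatives. The bound on $df_k$ is
automatic if the limit structures are constant.
\end{lemma}

\proof For each coordinate $g$ on the target we have
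$\LL(g\circ f_k)(Z)=\LL g(df_k(Z))$. The trace of this identity is a scalar
second order elliptic equation for $g\circ f_k$, whose right side is a smooth
function of $(z,f_k,df_k)$. The first assertion follows from the $W^{2,p}$ and
Schauder estimates. If the second one failed, Brody's reparametrization and the
first assertion would give a nonconstant bounded entire map $\C^n\to\C^n$. \qed

\smallskip
We shall use the following form of the reflection principle. Let $f(x,y)$ be
smooth for $x>0$, with bounded support and $|f|\le C(1+|\log x|)$. Assume that
$g=(\partial_x+i\partial_y)f$ is integrable and that $\re f\to0$ uniformly as
$x\to0$. Extend $f$ and $g$ by $f(-x,y)=-\overline{f(x,y)}$ and
$g(-x,y)=\overline{g(x,y)}$. Then
\begin{equation}\label{reflect}
(\partial_x+i\partial_y)f=g\quad\hbox{in the sense of distributions on }\R^2 .
\end{equation}
Indeed, integration by parts over $|x|>\delta$ leaves a boundary term which is
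$O(\sup_y|\re f(\delta,y)|+\delta|\log\delta|)$.

\section{The differential of a biholomorphism near the boundary}

\subsection{A linear system}
Choose smooth real vector fields $T'_1,\dots,T'_N$ on $\bar D'$, tangent to
$\Gamma'$, whose $(1,0)$ parts span $T^{1,0}\bar D'$ at every point. This is
possible because a real hyperplane spans $\C^n$ over $\C$. We take $T'_1=T'$ near
$\Gamma'$. For a biholomorphism $F$ we set
$$
G=F^{-1},\qquad Y_i=G_*T'_i,\qquad c_i=\partial x(Y_i).
$$

\begin{lemma}\label{system}
There are smooth $(0,1)$ forms $\eta_{ik}$ on $\bar D'$ such that, for every smooth
$(1,0)$ form $\beta$ on $\Omega$,
\begin{equation}\label{sys}
\db\big(\beta(Y_i)\big)+(\iota_{Y_i}d\beta)^{0,1}
=\sum_k\beta(Y_k)\,F^*\eta_{ik}.
\end{equation}
\end{lemma}

\proof For a field $\bar X'$ of type $(0,1)$ on $\bar D'$, the expression
$[T_i',\bar X']^{1,0}$ is linear over functions in $\bar X'$. So it equals
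$-\sum_k\eta_{ik}(\bar X')(T'_k)^{1,0}$ for suitable smooth forms $\eta_{ik}$.
The map $F$ preserves brackets and types. Hence for $\bar X$ of type $(0,1)$
$$
(L_{Y_i}\beta)(\bar X)=-\beta([Y_i,\bar X])
=\sum_k\beta(Y_k)\,F^*\eta_{ik}(\bar X).
$$
It remains to apply Cartan's formula to $L_{Y_i}\beta$. \qed

\subsection{Scaling}
We use a theorem of J.~Heinonen and P.~Koskela \cite[Theorem~4.9]{hk}: a
quasiconformal homeomorphism from a bounded $Q$-regular Loewner space onto a
bounded $Q$-regular linearly locally connected space, $Q>1$, is quasisymmetric.
The interior of a compact connected Riemannian manifold with smooth boundary has
all these properties, $Q$ being its dimension. So if $F$ is quasiconformal, then
$G$ extends to a quasisymmetric homeomorphism $\bar D'\to\bar D$. Near $\Gamma'$
we put $\lambda=(x\circ G)/x'$. We also regard $\lambda$ as a function near
$\Gamma$, by composition with $F$.

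\begin{lemma}\label{scale}
Let $F$ be quasiconformal. Then near $\Gamma'$
$$
C^{-1}\lambda\le|dG|\le C\lambda,\qquad |\nabla^2G|\le C\lambda/x',
$$
and $\lambda^{-1}d(x\circ G)-dx'\to0$ uniformly as $x'\to0$.
\end{lemma}

\proof It suffices to prove the assertions along a subsequence of any sequence
$q_k\to q\in\Gamma'$. Take half-space coordinates at $q$ and $G(q)$ whose first
components are $x'$ and $x$. Let $b_k$ be the projection of $q_k$ to $\Gamma'$.
Put $\delta_k=x'(q_k)$, $r_k=|G(q_k)-G(b_k)|$ and
$$
G_k(\zeta)=r_k^{-1}\big(G(b_k+\delta_k\zeta)-G(b_k)\big).
$$
These maps are normalized and uniformly quasisymmetric. So a subsequence
converges locally uniformly on the closed half-space to an injective map
$G_\infty$ into the closed half-space, which sends boundary to boundary. The
rescaled structures tend to constant ones. By Lemma~\ref{interior} the
convergence is smooth in the open half-space, and $G_\infty$ is holomorphic
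there. The function $x\circ G_\infty$ is nonnegative and pluriharmonic. It
vanishes on the boundary but not identically. Hence it equals $\gamma x'$ for some
$\gamma>0$. At $\zeta=(1,0,\dots,0)$ we obtain
$\lambda(q_k)=(\gamma+o(1))r_k/\delta_k$, and the assertions follow from the
convergence of the derivatives of $G_k$ at this point. \qed

\smallskip
By Lemma~\ref{scale}, $c_i=\lambda(\partial x'(T'_i)+o(1))$. As $T'_i$ is tangent
to $\Gamma'$, this gives
\begin{equation}\label{bdry}
\re c_i=o(\lambda),\qquad c_1=\lambda\,(i/2+o(1))\qquad (x\to0),
\end{equation}
where $i/2$ is the value in (\ref{collar}).

\begin{proposition}\label{lip}
Every quasiconformal biholomorphism is bi-Lipschitz. Moreover $\re c_i\to0$
uniformly as $x\to0$.
\end{proposition}

\proof By Lemma~\ref{scale} and quasiconformality, $|dF|\le C/\lambda$. The same
lemma gives $|d\log\lambda|=o(1/x')$ on $D'$, hence $|d\log\lambda|=o(1/x)$ on $D$.
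Thus $\lambda^{\pm1}\le Cx^{-1/2}$. It also gives $|dc_1|\le C\lambda/x$ on $D$.

By (\ref{bdry}) the function $f=i\log(-ic_1)$, with the principal branch, is
defined near $\Gamma$. It satisfies $\re f\to0$, $|f|\le C|\log x|$ and
$|df|\le C/x$. Equation (\ref{sys}) with $\beta=\partial x$ yields
$|\db f|\le C(1+\lambda^{-1})\le Cx^{-1/2}$. By (\ref{collar}) we get
$(\partial_x+iT)f=O(x^{-1/2})$.

Take local coordinates $(y,u)$ on $\Gamma$ with $T=\partial_y$, and multiply $f$
by a real cutoff function. For fixed $u$, (\ref{reflect}) shows that the reflected
function is, up to a constant factor, the Cauchy transform of a function with
bounded support which is $O(|x|^{-1/2})$. Such a transform is bounded, uniformly
in $u$. So $f$ is bounded, and hence so is $\log\lambda$. The proposition now
follows from Lemma~\ref{scale} and (\ref{bdry}). \qed

\section{Weighted norms}

In Sections 3--5 the map $F$ is bi-Lipschitz, say $|dF|+|dG|\le\Lambda$, and
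$\psi$ is a smooth real function on $\Omega$ which is independent of $x$. All
constants depend on $F$ only through $\Lambda$.

\subsection{Admissible tensors}
Embed $\bar D$ and $\bar D'$ in Euclidean spaces and put
$$
U(z)=(z,F(z),Y_1(z),\dots,Y_N(z)).
$$
Lemma~\ref{interior}, applied after dilating balls of radius comparable to $x$,
gives
\begin{equation}\label{cauchy}
|\nabla^lU|\le C_l\,x^{-l},\qquad l\ge0 .
\end{equation}
Call a tensor field {\sl admissible} if it is a finite sum of smooth tensor fields
on $\Omega$ multiplied by smooth functions of $U$. The complex linear map $dG$ is
determined by its values $Y_i$ on the vectors $T'_i$, and its determinant is
bounded away from zero. So in local coordinates the entries of $dG$ and of $dF$
are smooth functions of $U$. In particular the pullback by $F$ of a smooth form
on $\bar D'$ is admissible.

We denote by $R_m$ any quantity bounded by a finite sum of terms $|\nabla^lP|$
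with $l\le m$ and $P$ admissible. By (\ref{cauchy}), $R_m=O(x^{-m})$. By
(\ref{sys}), $\db(\beta(Y_i))$ is admissible. Hence for smooth vector fields
$X_1,\dots,X_m$ and a smooth $(1,0)$ form $\beta$,
\begin{equation}\label{dbar}
\db\big(X_1\cdots X_m\,\beta(Y_i)\big)=R_m .
\end{equation}

Fix an integer $s\ge1$ and put $K=4s+4$. For parameters $t\ge1$ and
$0<\varepsilon\le1$ let $w(x)=(x+\varepsilon)^{-2s}$ and
$$
\|f\|_m^2=\int_\Omega|f|^2x^{2m}w\,e^{t\psi}\,dv,\qquad E=\|\nabla^KU\|_K .
$$
The number $E$ is finite by (\ref{cauchy}). Our aim is to bound it independently
of $\varepsilon$.

From now on $C$ denotes constants independent of $t$ and $\varepsilon$, and $C_t$
denotes constants independent of $\varepsilon$. The tensors $P$ in the symbol $R_m$
depend on neither parameter. We write $B=O(E)$ if $B\le CE+C_t$. We write
$B=o(E)$ if for all $t$ and all $\eta>0$ there is a constant $C_{t,\eta}$,
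independent of $\varepsilon$, with $B\le\eta E+C_{t,\eta}$. Note that
$C_t\,o(E)=o(E)$ and $(o(E)O(E))^{1/2}=o(E)$. Suppose that $|f|$ is bounded by
$C_t$ times a fixed power of $1/x$. Splitting the integral at a small value of
$x$, we see that
\begin{equation}\label{small}
\|f\|_m\le C_t(E+1)\ \Longrightarrow\ \|x^\theta f\|_m=o(E)\quad(\theta>0).
\end{equation}
We fix a real cutoff function $\chi(x)$, equal to $1$ near $0$ and to $0$ near $1$.
Multiplication by $\chi$ changes the norms below by at most $C_t$.

\begin{lemma}\label{tame}
We have $\|R_m\|_m=O(E)$ for $2s\le m\le K$, and $\|R_{m-1}\|_m=o(E)$ for
$2s+1\le m\le K+1$.
\end{lemma}

\proof For $m\ge s$ we have $(x^{2m+1}w)'\ge x^{2m}w$. Integrating by parts in
$x$, we get Hardy's inequality
\begin{equation}\label{hardy}
\|f\|_m\le2\|\partial_xf\|_{m+1}+C_t\sup_{x=1}|f|
\qquad\hbox{if } f=O(x^{-m}).
\end{equation}
Define $Q\ge1$ on each segment $(0,1]\times\{p\}$ by
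$$
Q(x)^K=1+|\nabla^KU(x)|+\int_x^1|\nabla^KU(\sigma)|\,\frac{d\sigma}{\sigma}.
$$
Then $Q\le C/x$ by (\ref{cauchy}), and $\|Q^K\|_K=O(E)$ by (\ref{hardy}). Let
$1\le l<K$ and $x\le\rho\le1$. Taylor's formula at $\rho$ and (\ref{cauchy}) give
$$
|\nabla^lU(x)|\le C\rho^{-l}+\int_x^\rho\sigma^{K-l-1}|\nabla^KU|\,d\sigma
\le C\rho^{-l}+\rho^{K-l}Q(x)^K .
$$
Taking $\rho=\max(x,1/Q(x))$, we obtain $|\nabla^lU|\le CQ^l$. This also holds for
$l=K$. By the chain rule $|\nabla^KP|\le CQ^K$ for every admissible $P$. So
$\|\nabla^KP\|_K=O(E)$, and by (\ref{hardy})
\begin{equation}\label{down}
\|\nabla^lP\|_l=O(E),\qquad s\le l\le K .
\end{equation}
If $l<s$ and $m\ge2s$, then $x^mw^{1/2}|\nabla^lP|$ is bounded. This proves the
first assertion, and the second follows from (\ref{small}). \qed

\subsection{Integration by parts}
For $m\ge s$ we integrate by parts with respect to the measure
\begin{equation}\label{mu}
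\mu=V(x)e^{t\psi}dv,\qquad V(x)=x^{2m}w(x)\,\frac{x^2}{(x+\tau)^2},\qquad\tau>0 .
\end{equation}
The function $V$ is increasing, and uniformly in $\varepsilon$ and $\tau$
$$
|(\log V)'|\le C/x,\qquad|(\log V)''|\le C/x^2 .
$$
We shall only consider functions and fields $f$ which vanish near $x=1$ and satisfy
$\nabla^lf=O(x^{-m-l})$ for $l\le2$. The last factor of $V$ then makes all the
integrals converge and all the boundary terms vanish. In the final inequalities
we let $\tau\to0$. We write $\dv$ for the divergence with respect to $\mu$. A
smooth vector field $X$ on $\Omega$ satisfies $|\dv X|\le C(t+|Xx|/x)$.

\begin{lemma}\label{garding}
For functions $f$ as above,
\begin{itemize}
\item[(a)] $\|\nabla f\|_m\le C(\|\db f\|_m+t\|f\|_m+\|f\|_{m-1})$,
\item[(b)] $\|e_jf\|_m^2\le C(\|\db f\|_m^2+t\|f\|_m\|\nabla f\|_m)$,
\item[(c)] $\|\nabla f\|_m\le C(\|Tf\|_m+\|\db f\|_m+t\|f\|_m)$.
\end{itemize}
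\end{lemma}

\proof For a smooth field $X$ of type $(1,0)$, two integrations by parts give
$$
\int|Xf|^2\mu\le\int|\bar Xf|^2\mu+C\int\Big(t+\frac{|Xx|}{x}\Big)|f|\,|\nabla f|\,\mu .
$$
Summing over a spanning family of fields $X$ gives (a). The choice $X=e_j$ gives
(b), because $e_jx=0$. Finally $T$, the $e_j$ and the $(0,1)$ vectors span the
complexified tangent space, so (c) follows from (b). In (a) and (c) the term in
$\nabla f$ is absorbed before letting $\tau\to0$. \qed

\section{A Riemann--Hilbert problem for the normal components}

We begin with an estimate in the half-plane.

\begin{lemma}\label{model}
Let $m\ge s$. Let $f(x,y)$ be smooth for $x>0$, with bounded support. Suppose that
$f$ and $g=(\partial_x+i\partial_y)f$ are bounded, and that $\re f\to0$ uniformly
as $x\to0$. Then, with $C$ depending only on $m$,
$$
\iint_{x>0}|\partial_y^{m+1}f|^2x^{2m}w
\le C\iint_{x>0}\big(|\partial_x^mg|^2+|\partial_y^mg|^2\big)x^{2m}w .
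$$
\end{lemma}

\proof Apply the Fourier transform in $y$ to (\ref{reflect}). We get
$(\partial_x-\xi)\hat f=\hat g$ on $\R$, so that for $x>0$ and $\xi\ne0$
$$
|\hat f(x,\xi)|\le\int_0^\infty e^{-|\xi||x-\sigma|}
\big(|\hat g(\sigma,\xi)|+|\hat g(\sigma,-\xi)|\big)\,d\sigma .
$$
Put $\omega=x^{2m}w$. We apply Plancherel's theorem and dilate $x$ by $|\xi|$, which
replaces $\varepsilon$ by $|\xi|\varepsilon$. It then suffices to prove, for all
$\varepsilon>0$, that
\begin{equation}\label{oned}
\int_0^\infty\omega(x)\Big(\int_0^\infty e^{-|x-\sigma|}|h(\sigma)|\,d\sigma\Big)^2dx
\le C\int_0^\infty\omega\,\big(|h^{(m)}|^2+|h|^2\big)\,dx .
\end{equation}
Since $\omega$ increases and $w$ decreases,
$\omega(x)\le\omega(\sigma)(1+|x-\sigma|)^{2m}$ for $\sigma\ge1$. So the
contribution of $\sigma\ge1$ is estimated by Young's inequality. The contribution
of $\sigma\le1$ is at most $C\omega(1)(\int_0^1|h|)^2$. Taylor's formula at $1$ gives
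$$
\int_0^1|h|\le C\int_0^1x^m|h^{(m)}|+C\int_1^2\big(|h|+|h^{(m)}|\big).
$$
Now $\omega(1)x^{2m}\le\omega(x)$ on $(0,1]$, and $\omega(1)\le\omega(x)$ on
$[1,2]$. So (\ref{oned}) follows from the Cauchy--Schwarz inequality. \qed

\smallskip
The next estimate has one derivative more than Lemma~\ref{tame} for the same
weight.

\begin{proposition}\label{gain}
Each function $c=c_i$ satisfies
$$
\|T^{m+1}c\|_m=O(E)\quad(2s+2\le m\le K-1),\qquad
\|\nabla T^{K-1}c\|_{K-1}=O(E).
$$
\end{proposition}

\proof Let $g=(\partial_x+iT)c$. By (\ref{collar}) and (\ref{sys}), $g$ is the sum
of an admissible function and of $xXc$, where $X$ is a smooth vector field. So $g$
is bounded and $\nabla^lg=R_l+xR_{l+1}$. Let $2s+1\le m\le K-1$. By
Lemma~\ref{tame} and (\ref{small}),
$$
\|\nabla^mg\|_m=O(E),\qquad \|\nabla^lg\|_m+\|\nabla^lc\|_m=o(E)\quad(l<m).
$$
Also $\partial_x^mc-(-iT)^mc$ is a sum of derivatives of $g$ of order $m-1$.

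Take coordinates $(y,u)$ on $\Gamma$ with $T=\partial_y$, and a real cutoff
function $\theta(y,u)$ supported in the chart. By Proposition~\ref{lip} we may
apply Lemma~\ref{model} to $f=\chi\theta e^{t\psi/2}c$ for each $u$. Integrate in
$u$ and sum over finitely many charts. Factors depending on $t$ appear only when a
derivative falls on $e^{t\psi/2}$. By the above estimates we obtain
\begin{equation}\label{twopass}
\|T^{m+1}c\|_m\le O(E)+C_t\|T^mc\|_m .
\end{equation}
With Lemma~\ref{tame} this first gives $\|T^{m+1}c\|_m\le C_t(E+1)$. If
$m\ge2s+2$, we use this bound for $m-1$ together with (\ref{small}), and find
\begin{equation}\label{Tm}
\|T^mc\|_m=\|xT^mc\|_{m-1}=o(E).
\end{equation}
Now (\ref{twopass}) gives the first assertion. For the second, apply
Lemma~\ref{garding}(c) to $\chi T^{K-1}c$ with $m=K-1$. The three terms on its
right side are estimated by the first assertion, by (\ref{dbar}) and by
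(\ref{Tm}). \qed

\section{The tangential components}

We now study the vector fields
$$
W_i=\chi\,L_T^KY_i,\qquad Z_i=W_i^{1,0}.
$$
Fix finitely many smooth $(1,0)$ forms $\beta$ which span at every point of
$\Omega$, and write $|\db Z|=\sum_\beta|\db(\beta(Z))|$.

\subsection{Structure of the highest derivatives}

\begin{proposition}\label{structure}
\begin{itemize}
\item[]
\item[(i)] $E\le C\sum_i\|Z_i\|_K+o(E)$.
\item[(ii)] $\|Z_i\|_K+\|\db Z_i\|_K+\|Z_ix\|_{K-1}=O(E)$.
\item[(iii)] For each $i$ there are a function $a$ and a $(0,1)$ form $\alpha$,
vanishing near $x=1$, such that
$$
(\iota_{W_i}d\partial x)^{0,1}=\db a+\alpha,\qquad
\|a\|_{K-1}+\|\alpha\|_{K-1}=O(E),
$$
and $\nabla^la=O(x^{-K-l})$ for all $l$.
\end{itemize}
\end{proposition}

\proof For every smooth $(1,0)$ form $\beta$,
\begin{equation}\label{leib}
\beta(L_T^KY_i)=T^K\big(\beta(Y_i)\big)
+\sum_{l=1}^K(-1)^l\binom Kl T^{K-l}\big((L_T^l\beta)(Y_i)\big).
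\end{equation}
The sum is $R_{K-1}$ and its differential is $R_K$. So (\ref{dbar}) gives
$\db Z_i=R_K$. For $\beta=\partial x$ we get $Z_ix=\chi T^Kc_i+R_{K-1}$. Hence (ii)
follows from Lemma~\ref{tame} and Proposition~\ref{gain}.

To prove (i), let $f=\beta(Y_i)$ and $1\le l\le K$. Apply Lemma~\ref{garding}(c)
with $m=K$ to $\chi X_1\cdots X_{l-1}T^{K-l}f$, where the $X_j$ run over a finite
spanning family of smooth fields. The function itself, its $\db$ and all
commutator terms are $R_{K-1}$. Thus
$$
\|\nabla^lT^{K-l}f\|_K\le C\|\nabla^{l-1}T^{K-l+1}f\|_K+o(E).
$$
By iteration and (\ref{leib}), $\|\nabla^Kf\|_K\le C\|Z_i\|_K+o(E)$. The real field
$Y_i$ is a linear combination, with smooth coefficients, of the functions
$\beta(Y_i)$ and their conjugates. Also $\nabla^KF=R_{K-1}$. This proves (i).

For (iii) it suffices to argue without the factor $\chi$. By (\ref{sys}) the form
$$
\sigma=dc_i+\iota_{Y_i}d\partial x-\sum_kc_kF^*\eta_{ik}
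$$
is of type $(1,0)$. Apply $T^K$ to the identity $\sigma(\bar X)=0$, where $\bar X$
is a smooth $(0,1)$ field. This gives
$$
|(L_T^K\sigma)^{0,1}|\le C\sum_{l<K}|L_T^l\sigma|\le C|\nabla T^{K-1}c_i|+R_{K-1}.
$$
So $\|(L_T^K\sigma)^{0,1}\|_{K-1}=O(E)$ by Proposition~\ref{gain}. On the other hand
$$
L_T^K\sigma=dT^Kc_i+\iota_{L_T^KY_i}d\partial x+R_{K-1}
-\sum_k\sum_{l=0}^K\binom Kl T^lc_k\cdot L_T^{K-l}F^*\eta_{ik}.
$$
We put $-T^Kc_i$ into $a$. It remains to show that the $(0,1)$ part of each
product $T^lc\cdot L_T^{K-l}F^*\eta$ in the last sum has the form required in
(iii).

If $l>K/2$, the product is bounded by $Cx^{l-K}|T^lc|$. Its norm
$\|\cdot\|_{K-1}$ is at most $C\|T^lc\|_{l-1}$, which is $O(E)$ by
Proposition~\ref{gain}, since $l-1\ge2s+2$. We put it into $\alpha$.

Let $l\le K/2$ and $m=K-l-1$. The function $q=F^*\eta(T)$ and the form
$\iota_TF^*d\eta$ are admissible. By Cartan's formula,
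$$
L_T^{m+1}F^*\eta=dT^mq+L_T^m(\iota_TF^*d\eta)=dT^mq+R_m .
$$
By (\ref{cauchy}) and (\ref{dbar}), $|T^lc|+|\db T^lc|\le Cx^{-l}$. Hence the
$(0,1)$ part of the product equals
$$
\db\big(T^lc\cdot T^mq\big)+x^{-l}R_m,\qquad\hbox{and}\qquad T^lc\cdot T^mq=x^{-l}R_m .
$$
Since $m\ge2s$, we have $\|x^{-l}R_m\|_{K-1}=\|R_m\|_m=O(E)$. The pointwise bounds
for $a$ follow from (\ref{cauchy}). \qed

\smallskip
In the rest of this section we fix $i$ and write $Z=Z_i$ and $W=Z+\bar Z$. The
measure $\mu$ is given by (\ref{mu}) with $m=K$.

\subsection{Concentration on the Levi null space}

\begin{proposition}\label{null}
For every $j$ we have $\|d\partial x(Z,\bar e_j)\|_K=o(E)$.
\end{proposition}

\proof Put $e=e_j$ and $\ell=d\partial x(Z,\bar e)$. By
Proposition~\ref{structure}(iii),
$$
\ell=\bar ea+\alpha(\bar e)-d\partial x(\bar Z,\bar e).
$$
We multiply by $\bar\ell$ and integrate against $\mu$. It suffices to show that each
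of the three resulting terms is bounded by $o(E)O(E)$. For the second one this is
clear, since $\|\alpha\|_K=o(E)$.

The function $\ell$ is a component of $Z$, so $\|\ell\|_K+\|\db\ell\|_K=O(E)$ and
$\|\ell\|_{K+1}+\|\db\ell\|_{K+1}=o(E)$. Apply Lemma~\ref{garding} with $m=K+1$.
Part (a) gives $\|\nabla\ell\|_{K+1}=O(E)$, and then part (b) gives
$\|e\ell\|_{K+1}=o(E)$. Since $ex=0$, integration by parts yields
$$
\Big|\int\bar ea\cdot\bar\ell\,\mu\Big|
\le\|a\|_{K-1}\big(\|e\ell\|_{K+1}+Ct\|\ell\|_{K+1}\big)=O(E)\,o(E).
$$

The third term is, up to sign, the conjugate of $\int f\mu$, where
$f=\ell\cdot\overline{d\partial x(\bar Z,\bar e)}$. This is a product of two
functions which are complex linear in $Z$. Thus
$|f|+|\db f|\le C|Z|(|Z|+|\db Z|)$. Choose a smooth $(0,1)$ field $\bar X$ with
$\bar Xx=1$, and put $V_1(x)=\int_0^xV$. Then $V=\bar XV_1$ and $V_1\le xV$.
Integrating by parts, we get
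$$
\Big|\int f\mu\Big|\le Ct\int x\,(|f|+|\db f|)\,\mu
\le Ct\,\|Z\|_{K+1}\big(\|Z\|_K+\|\db Z\|_K\big)=o(E)\,O(E).\qed
$$

\subsection{The basic estimate}

\begin{proposition}\label{bochner}
We have
$$
t\int_\Omega\LL\psi(Z)\,x^{2K}w\,e^{t\psi}dv\le CE^2+C_t .
$$
\end{proposition}

\proof Let $\dv_0$ be the divergence with respect to $dv$. Put
$S=[\bar Z,Z]^{1,0}$ and $B=\bar Z(\dv_0Z)-\dv_0S$. We claim that
\begin{equation}\label{B}
|B|\le C(|Z|^2+|\db Z|^2).
\end{equation}
Write $Z=Z^jX_j$ in a local frame of $T^{1,0}$, with summation over repeated
indices, and let $[\bar X_j,X_k]^{1,0}=\gamma_{jk}^lX_l$. Then
$S=(\bar Z^j\bar X_jZ^l+\bar Z^jZ^k\gamma^l_{jk})X_l$. Note that $X_l\bar Z^j$ is the
conjugate of $\bar X_lZ^j$. Modulo terms bounded by the right side of (\ref{B}),
both $\bar Z(\dv_0Z)$ and $\dv_0S$ are therefore equal to
$$
\bar Z^jX_k\bar X_jZ^k+\bar Z^j\gamma_{jk}^lX_lZ^k .
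$$
This proves (\ref{B}).

Let $\varphi=t\psi+\log V$, so that $\dv Z=\dv_0Z+Z\varphi$. By (\ref{levi}),
$$
\bar Z(\dv Z)=\dv S+\LL\varphi(Z)+B .
$$
Integrate this identity against $\mu$. With $h=(\log V)'$ we obtain
\begin{equation}\label{id}
\int|\dv Z|^2\mu+t\int\LL\psi(Z)\mu
=-\int\big(B+h'|Zx|^2+h\,\LL x(Z)\big)\mu .
\end{equation}
By (\ref{B}) and Proposition~\ref{structure}(ii), the first two terms on the right
contribute at most $CE^2+C_t$.

The last term involves the Levi form of the boundary and the unbounded factor $h$.
Since $d\partial x(\bar Z,\bar Z)=0$, Proposition~\ref{structure}(iii) gives
$$
-\LL x(Z)=d\partial x(W,\bar Z)=\bar Za+\alpha(\bar Z).
$$
Integrating by parts, we find
$$
-\int h\,\LL x(Z)\mu
=\int\big(h\,\alpha(\bar Z)-h'a\,\bar Zx-h\,a\,\overline{\dv Z}\big)\mu .
$$
The modulus of this expression is at most
$$
C\|\alpha\|_{K-1}\|Z\|_K+C\|a\|_{K-1}\|Zx\|_{K-1}+C\|a\|_{K-1}^2+\int|\dv Z|^2\mu .
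$$
The last integral cancels the first term of (\ref{id}). The other terms are at most
$CE^2+C_t$. It remains to let $\tau\to0$. \qed

\section{Boundary regularity of biholomorphisms}

\subsection{The extension theorem}

\begin{theorem}\label{main}
Let $(\bar D,J)$ and $(\bar D',J')$ be compact connected almost complex manifolds
with smooth boundary. Suppose that at least one of the two boundaries carries no
Levi current. For a biholomorphism $F:D\to D'$ the following conditions are
equivalent:
\begin{itemize}
\item[(a)] $F$ is quasiconformal;
\item[(b)] $F$ is bi-Lipschitz;
\item[(c)] $F$ extends to a $\CC^\infty$ diffeomorphism from $\bar D$ onto $\bar D'$.
\end{itemize}
Moreover, for every $k$ the $\CC^k(\bar D)$ norm of $F$ is bounded in terms of $k$,
the two manifolds and $\sup|dF|+\sup|dF^{-1}|$.
\end{theorem}

\proof Clearly (c) implies (a), and (a) implies (b) by Proposition~\ref{lip}.
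Assume (b). Exchanging $F$ and $G$ if necessary, we may suppose that $\Gamma$
carries no Levi current. Take $\psi$ from Lemma~\ref{weight} and fix $s\ge1$.

Integrate (\ref{pos}) for $Z=Z_i$ against $x^{2K}we^{t\psi}dv$. The norms
$\|Z_ix\|_K$ and $\|x^{1/2}Z_i\|_K$ are $o(E)$, by
Proposition~\ref{structure}(ii) and (\ref{small}). Together with
Propositions~\ref{null} and~\ref{bochner} this gives
$\|Z_i\|_K\le Ct^{-1/2}E+o(E)$. By Proposition~\ref{structure}(i),
$$
E\le Ct^{-1/2}E+o(E).
$$
Fix $t$ so large that $Ct^{-1/2}\le1/2$. Since $E$ is finite, it is bounded
independently of $\varepsilon$. By (\ref{down}) so is $\|\nabla^sU\|_s$. Letting
$\varepsilon\to0$, we get $\nabla^sU\in L^2(\Omega)$.

As $s$ is arbitrary, Sobolev's theorem shows that $U$, and hence $F$, is smooth up
to $\Gamma$, with the stated bounds. The extension is a homeomorphism, and its
differential is invertible along $\Gamma$ by (b). So it is a diffeomorphism.

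If we have exchanged $F$ and $G$, the bounds for the inverse map follow from the
chain rule. \qed

\subsection{Regularity of diffeomorphisms}
The hypothesis on the boundary is easily checked in many situations.

\begin{proposition}\label{cases}
The boundary $\Gamma$ carries no Levi current in each of the following cases:
\begin{itemize}
\item[(i)] there is a smooth strictly plurisubharmonic function on a neighborhood
in $\bar D$ of the set $\{p\in\Gamma:\NN_p\ne0\}$;
\item[(ii)] the Levi form of $\Gamma$ is nondegenerate, of any signature;
\item[(iii)] $n=2$ and $\Gamma$ is of finite type, that is, the iterated brackets of
complex tangent fields span $T\Gamma$.
\end{itemize}
\end{proposition}

\proof Cases (i) and (ii) follow from the definition. In case (iii) suppose that
$\nu$ is a Levi current, and let $\Sigma\subset\Gamma$ be the projection of its
support. If a smooth real function $f$ vanishes on $\Sigma$, then
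$0=\int\LL(f^2)\,d\nu=2\int|Zf|^2d\nu$. Since $H$ has rank one, the complex
tangential derivatives of $f$ also vanish on $\Sigma$. We start with the Levi form
of $\Gamma$, which is a scalar function vanishing on $\Sigma$. All its iterated
complex tangential derivatives then vanish on $\Sigma$. So all the brackets are
complex tangent at the points of $\Sigma$, a contradiction. \qed

\begin{corollary}
Let $(M,J)$ be an almost complex manifold with a smooth strictly plurisubharmonic
function, and let $D$ be any relatively compact smoothly bounded domain in $M$.
Then every quasiconformal biholomorphism from $D$ onto a relatively compact smoothly
bounded domain in an almost complex manifold extends to a $\CC^\infty$
diffeomorphism of the closures.
\end{corollary}

This applies to Stein manifolds. It also applies to any smoothly bounded domain in
$\C^n$ equipped with a smooth structure that is $\CC^1$ close to the standard one,
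since $|z|^2$ remains strictly plurisubharmonic.

Theorem~\ref{main} can be restated as a regularity criterion for diffeomorphisms.
In \cite[Theorem~4]{cgs1} such a criterion was proved for $\CC^1$ diffeomorphisms of
the closures, with both structures strictly pseudoconvex.

\begin{theorem}
Let $(\bar D,J)$ be a compact connected almost complex manifold whose boundary
carries no Levi current. Let $\bar D'$ be any compact smooth manifold with boundary,
and let $\phi:D\to D'$ be a smooth quasiconformal diffeomorphism. Then $\phi$ extends
to a $\CC^\infty$ diffeomorphism of the closures if and only if $\phi_*J$ extends
smoothly to $\bar D'$.
\end{theorem}

\proof The condition is clearly necessary. For the converse, apply
Theorem~\ref{main} with $J'=\phi_*J$. \qed

\smallskip
The bounds in Theorem~\ref{main} and Ascoli's theorem give a compactness principle.

\begin{corollary}
Under the hypothesis of Theorem~\ref{main}, for every $\Lambda$ the set of
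biholomorphisms with $|dF|\le\Lambda$ and $|dF^{-1}|\le\Lambda$ is compact in
$\CC^\infty(\bar D,\bar D')$.
\end{corollary}

\subsection{The role of the hypotheses}
The condition on Levi currents cannot be omitted, even for complex manifolds. Let
$\Delta$ be the unit disc, let $X$ be a complex torus of dimension one, and put
$D=\Delta\times X$. For every $k\ge1$ the map
$$
(\zeta,z)\mapsto\big(\zeta,\,z+(1-\zeta)^{k+1/2}\big)
$$
is an automorphism of $D$ which is of class $\CC^k$ on $\bar D$ but not of class
$\CC^{k+1}$. Here the curves $\{\zeta\}\times X$ with $|\zeta|=1$ define Levi
currents. Deeper examples of irregular biholomorphisms in complex manifolds are due
to D.~Barrett \cite{ba86}.

We have not proved that every biholomorphism is quasiconformal when there is no
Levi current. By Theorem~\ref{main}, the smooth extension problem for such
manifolds, and in particular for all smoothly bounded domains in $\C^n$, is
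equivalent to this single estimate on first derivatives.

\end{document}
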